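# Soliton resolution and universal blow-up scale for the logarithmic Keller–Segel equation in dimension three and higher

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Keller–Segel equation with logarithmic interaction on $\mathbb R^d$, $d\ge3$, without symmetry or smallness assumptions. We prove that every finite-time singularity carries an integer multiple of the critical mass. It resolves, continuously in time, into stationary states whose positions approach the set of central configurations. A single stationary state always concentrates at the scale $\ell_*\sqrt{T-t}\,|\log(T-t)|^{-1/(d-2)}$, with an explicit constant $\ell_*(d)$. The same law, with other constants, governs all collisions of two stationary states, and we show that such collisions occur. This determines the blow-up profile and scale of all solutions below three times the critical mass. The proof rests on a Liouville theorem for eternal solutions and on localized moment identities.

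## 1. Introduction

### 1.1. Dynamics of the logarithmic Keller–Segel equation and main results

Let $d\ge 3$. This article concerns the equation
$$
\partial_tu=\Delta u+2d\,\nabla\cdot(u\,K*u)\quad\text{on }\mathbb R^d,\qquad K(x)=\nabla\log|x|=\frac{x}{|x|^2},\qquad u(0)=u_0\ge0. \tag{1.1}
$$
Calvez, Perthame and Sharifi Tabar [CPS] proposed it as a chemotaxis model with a critical mass in every dimension. It is also the mean-field equation of the attractive log gas [BJW, CRS]. For $d=2$, the function $8\pi u$ solves the classical parabolic-elliptic Keller–Segel system. For $d=4$, the function $n=64\pi^2u$ solves $n_t=\Delta n-\nabla\cdot(n\nabla v)$, $\Delta^2v=n$, an elliptic version of chemotaxis with indirect signal production [FS].

We take $0\ne u_0\in L^1\cap L^\infty$. Since $\|K*u\|_{L^\infty}\lesssim\|u\|_{L^1\cap L^\infty}$, a fixed point argument gives a unique maximal solution on $[0,T)$, depending continuously on $u_0$. It is smooth and positive for $t>0$, and it is unbounded if $T<\infty$. The mass $M=\int u$ is conserved, and it is unchanged by the symmetry $u\mapsto\lambda^du(\lambda^2t,x_0+\lambda x)$. When the second moment is finite,
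$$
\frac d{dt}\int|x|^2u=2dM(1-M), \tag{1.2}
$$
and the free energy satisfies
$$
\mathcal F[u]=\int u\log u+d\iint\log|x-y|\,u(x)u(y),\qquad \frac{d}{dt}\mathcal F[u]=-\int\frac{|\nabla u+2d\,u\,K*u|^2}{u}. \tag{1.3}
$$
The critical mass is thus $1$. It is the mass of the stationary states
$$
U_{\lambda,y}(x)=\frac1{\lambda^{d}}U\Big(\frac{x-y}\lambda\Big),\qquad U(x)=\frac{c_d}{(1+|x|^2)^d},\qquad c_d=\frac{\Gamma(d)}{\pi^{d/2}\Gamma(d/2)}. \tag{1.4}
$$

Blow-up has been studied extensively in the plane. Senba and Suzuki [SS] proved the formation of Dirac masses, and Suzuki [S] their quantization. Solutions concentrating one stationary state at a scale of order $\sqrt{T-t}\,e^{-\sqrt{|\log(T-t)|/2}}$ were constructed in [HV, RS, CGMN1]. This scale is universal among radial solutions [Mi, BC2]. A collision of two stationary states was predicted in [SSV] and constructed in [CGMN2]. At the critical mass, Buseghin and Collot [BC1] determined the infinite-time concentration of all solutions with finite second moment.

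For $d\ge3$, the threshold is identified in [CPS], and [CRS] points out how little else is known about (1.1). Radial collapse for a related four-dimensional system is proved in [MLL]. We know of no published result on the mass, the profile or the scale of the singularities of (1.1). The kernel is no longer Newtonian, so even radial solutions do not obey a local scalar equation for the partial mass.

A *configuration* is a tuple $Z=(z_1,\dots,z_N)$ of distinct points. We set
$$
W_j(z)=2d\sum_{i\ne j}\log|z-z_i|-\frac{|z|^2}4,\qquad \sigma_j(Z)=-\frac2d\Delta W_j(z_j)=1-4(d-2)\sum_{i\ne j}\frac1{|z_i-z_j|^{2}}. \tag{1.5}
$$
The configuration is *central* if $\nabla W_j(z_j)=0$ for all $j$.

**Theorem 1.1 (Quantization and soliton resolution).** *One has $T<\infty$ if and only if $M>1$. In that case there are a finite nonempty set $\mathcal S\subset\mathbb R^d$, integers $N(x_0)\ge1$ and a function $u^*\in L^1$ such that, as $t\to T$,*
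$$
u(t)=\sum_{x_0\in\mathcal S}\ \sum_{j=1}^{N(x_0)}U_{\lambda_j(t),\,x_0+\sqrt{T-t}\,z_j(t)}+u^*+o_{L^1}(1),\qquad \lambda_j(t)=o(\sqrt{T-t}). \tag{1.6}
$$
*The parameters $\lambda_j,z_j$ depend on $x_0$. The tuple $(z_j(t))_j$ is bounded, and its limit points form a compact connected set $\mathcal Z(x_0)$ of central configurations.*

The decomposition determines each $\lambda_j$ up to a factor $1+o(1)$. Our main result computes it. Write
$$
\lambda_*(t)=\sqrt{T-t}\ |\log(T-t)|^{-\frac1{d-2}}.
$$

**Theorem 1.2 (Universal blow-up scale).** *Let $x_0\in\mathcal S$.*

*(i) If $N(x_0)=1$, then*
$$
\lambda_1(t)=(\ell_*+o(1))\lambda_*(t),\qquad \ell_*^{\,d-2}=\frac{2^d\,\Gamma(d/2)^2\,\Gamma(d/2+1)}{(d-2)^2\,\Gamma(d)}. \tag{1.7}
$$

*(ii) For any $N(x_0)$, if all the $\sigma_j$ are positive on $\mathcal Z(x_0)$, then $\lambda_j(t)\approx\lambda_*(t)$ for every $j$.*

*(iii) If in addition $\mathcal Z(x_0)$ lies in the $O(d)$-orbit of one configuration $Z$, then $\lambda_j/\lambda_*\to\ell_j$, where $(\ell_j)$ is the unique positive solution of*
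$$
\sigma_j\,\ell_j^2=(d-2)^2c_d\sum_iC_{ji}\,e^{W_i(z_i)}\ell_i^{\,d},\qquad 1\le j\le N(x_0). \tag{1.8}
$$
*Here $C=C(Z)$ is the capacity matrix defined in (5.4).*

**Remark.** One finds $\ell_*=3\pi^{3/2}/4$ for $d=3$ and $\ell_*=2/\sqrt3$ for $d=4$. We do not determine the scales when some $\sigma_j$ fails to be positive, which requires $N\ge3$. We also do not prove that $\mathcal Z(x_0)$ is a single configuration.

### 1.2. Classification below three times the critical mass

**Corollary 1.3.** *Theorem 1.2(iii) applies whenever $N(x_0)\le2$, and whenever $N(x_0)=3$ and $d\le7$. It therefore describes every singularity when $M<3$, and when $M<4$ if $d\le7$. For $N(x_0)=2$, one has $\ell_1=\ell_2$, and the two centres are at distance $(1+o(1))\sqrt{8d(T-t)}$.*

*Proof.* Central configurations satisfy $\sum z_j=0$, hence
$$
\sum_{i\ne j}\Big(\frac1{2N}-\frac{2d}{|z_i-z_j|^{2}}\Big)(z_j-z_i)=0 .
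$$
For $N=2$ this gives $|z_1-z_2|^2=8d$ and $\sigma_j=\frac{d+2}{2d}$. For $N=3$, a non-collinear solution is an equilateral triangle of squared side $12d$, with $\sigma_j=\frac{d+4}{3d}$. A collinear solution is $(-\sqrt{6d}\,e,0,\sqrt{6d}\,e)$ with $|e|=1$, up to relabelling: it is a critical point of the function $\mathcal E$ of Section 4.3, which is strictly concave on ordered collinear configurations. There $\min_j\sigma_j=\frac{8-d}{3d}$.

In each case there are finitely many orbits, and $\mathcal Z(x_0)$ is connected. For $N=2$, symmetry and uniqueness in (1.8) give $\ell_1=\ell_2$. ∎

**Theorem 1.4 (Existence of collisions).** *The blow-up time is continuous on $\{0\le u_0\in L^1\cap L^\infty:\ M>1\}$. For every $M\in(2,3)$ there is a smooth even datum of mass $M$ for which $\mathcal S=\{0\}$ and $N(0)=2$.*

### 1.3. Strategy, novelties, and organization of the article

#### 1.3.1. Outline of the proof

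**Step 1.** *Quantization.* At the parabolic scale, the solution approaches a sum of unit Dirac masses. This step adapts the symmetrization of [SS], and the weak scaling limits and residual vanishing argument of [S].

**Step 2.** *Rigidity.* Eternal solutions of finite mass are stationary. This gives the profile at all times close to $T$.

**Step 3.** *Two moment laws.* Let $\tau=-\log(T-t)$ and $\nu_j=\lambda_j/\sqrt{T-t}$, and let $a_j$ be the excess of mass near the $j$-th centre. The second moment forces $a_j\simeq\sigma_j\nu_j^2/(2(d-2))$. The moment of order $d+2$ shows that mass leaves each core at a rate of order $\nu_j^d$. Together they give $\nu_j\approx\tau^{-1/(d-2)}$.

Several tools have planar counterparts in [BC1]. These are $\varepsilon$-regularity by rescaling, the identification of the profile from vanishing dissipation, the control of the centre by localized first moments, and the use of the second moment to fix the scale.

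#### 1.3.2. Novelties and difficulties

*(i) Monotonicity along backward parabolas.* The free energy is not bounded below at supercritical mass, and rescaled limits have no moment bound a priori. We show that the part of the second moment lying outside a thin backward parabola is almost nonincreasing (Lemma 4.2).

*(ii) Analysis by test functions.* We never linearize around $U$. For test functions that are flat at the centres, the equation is its linearization around Dirac masses, up to a core term controlled by lower moments (Lemma 5.1). This lets us treat arbitrary data and several centres without spectral information.

*(iii) Exclusion of faster concentration.* A pair of compactly supported test functions shows that the excess mass controls the second moment and decays slowly (Proposition 6.2).

#### 1.3.3. Organization of the article

Sections 2 and 3 fix the notation and the class of limit solutions. Theorem 1.1 is proved in Section 4. Section 5 contains the linearized analysis, Section 6 the proof of Theorem 1.2, and Section 7 that of Theorem 1.4. The appendix is devoted to $\varepsilon$-regularity.

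## 2. Notation

We write $[x]=\min(|x|,1)$, $\langle x\rangle=(1+|x|^2)^{1/2}$ and $U_{0,y}=\delta_y$. Radial functions are identified with their profiles. The cut-off $\chi$ is smooth, radial and nonincreasing, equal to $1$ on $B_1$ and to $0$ outside $B_2$. Vague and narrow convergence are tested against $C_c$ and $C_b$ respectively.

The notation $A\lesssim B$ means $A\le CB$, and $A\approx B$ means $A\lesssim B\lesssim A$. Constants may depend on $d$ and on a bound for the mass. From Section 5 on, they may also depend on the solution. We use throughout
$$
q=d-\tfrac12>2,\qquad L_0=\Delta-2d\,K\cdot\nabla,\qquad L_0|y|^p=p(p-d-2)|y|^{p-2}.
$$
We recall that $\int_{B_1}U=\frac12$ and $\int|x|^2U=\frac d{d-2}$.

## 3. Limit solutions and parabolic regularization

Since $K$ is odd, solutions of (1.1) satisfy
$$
\frac d{dt}\int\phi\,u=\mathcal Q_u[\phi],\qquad \mathcal Q_\mu[\phi]=\int\Delta\phi\,d\mu-d\iint\rho_\phi\,d\mu\,d\mu, \tag{3.1}
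$$
where $\rho_\phi(x,y)=K(x-y)\cdot(\nabla\phi(x)-\nabla\phi(y))$. This kernel is the average over the segment $[x,y]$ of the second derivative of $\phi$ along that segment. Hence
$$
\Big|\frac d{dt}\int\phi\,u\Big|\lesssim\|D^2\phi\|_{L^\infty}. \tag{3.2}
$$

**Definition 3.1.** A *limit solution* on an interval $I$ is a vaguely continuous family of measures $(\mu_t)_{t\in I}$ with the following property. On each compact subinterval of the interior of $I$, it is at every time the vague limit of one sequence of smooth solutions, with masses bounded by a fixed constant.

By (3.2) and the Arzelà–Ascoli theorem, limit solutions with a common mass bound form a compact class. This class is invariant under translations and scaling. If $T<\infty$, then $u$ extends to a limit solution on $[0,T]$, whose final value we call $\mu_T$.

For $\phi\in C_c^2$, the kernel $\rho_\phi$ is bounded, continuous off the diagonal, and vanishes at infinity. Passing to the limit in its semicontinuous envelopes shows that limit solutions satisfy (3.1) for a.e. $t$, with the convention that $\rho_\phi(x,x)$ is some number between the extreme eigenvalues of $D^2\phi(x)$. By truncation, this extends to $\phi\in C^2_b$. It also extends to $\phi$ with bounded Hessian when the second moments are locally bounded.

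**Lemma 3.2.** *Let $\mu$ be a limit solution on $I$.*

*(i) Its mass $m$ is constant. If its second moment is finite at one time, it is finite at all times and has derivative $2dm(1-m)$.*

*(ii) An atom of $\mu_{t_0}$ has mass at most $1$ if $t_0<\sup I$, and at least $1$ if $t_0>\inf I$.*

*(iii) If $\sup I=\infty$, then $m\le1$. If $I=\mathbb R$, then $m\in\{0,1\}$.*

*(iv) Suppose that $t_0$ is interior and that $x_0$ is not an atom of $\mu_{t_0}$. Then $\mu$ is a classical solution near $(t_0,x_0)$, and the approximating solutions converge there with all their space derivatives.*

*Proof.* For (i), apply (3.2) to $\chi(x/R)$. Then apply (3.1) to $R^2g(|x|/R)$, with $g$ the bounded function defined in Section 4.1. As $R\to\infty$, this function increases to $|x|^2$, while its Hessian stays bounded and tends to $2I$ locally uniformly.

By (i), a limit solution equal to $m'\delta_0$ at time $0$ has second moment $2dm'(1-m')t$, which must be nonnegative. Rescaling $\mu$ around $(t_0,x_0)$ by factors tending to $0$ produces such a solution with $m'=\mu_{t_0}(\{x_0\})$. Factors tending to $\infty$ give $m'=m$. This proves (ii) and (iii).

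In (iv), by (3.2), the approximating solutions have small mass in a small ball around $x_0$ for times near $t_0$. Lemma A.1 then applies. ∎

## 4. Soliton resolution

### 4.1. Test functions near a Dirac mass

**Lemma 4.1.** *Let $s\ge1$. Suppose that $\nabla\varphi(0)=0$ and $|D^2\varphi(x)|\le[x]^s$ on a ball centred at $0$, or on $\mathbb R^d$. Let $\mu$ be a measure of mass $m$ carried by this set. Then*
$$
\mathcal Q_\mu[\varphi]=\int L_0\varphi\,d\mu-2d(m-1)\int K\cdot\nabla\varphi\,d\mu-d\iint e_\varphi\,d\mu\,d\mu, \tag{4.1}
$$
*where the symmetric kernel $e_\varphi(x,y)=\rho_\varphi(x,y)-\rho_\varphi(x,0)-\rho_\varphi(y,0)$ satisfies*
$$
|e_\varphi(x,y)|\lesssim[y]\,[x]^{s-1}\qquad\text{for }|y|\le|x|. \tag{4.2}
$$
*If $s=q$, then for every $\epsilon>0$,*
$$
\iint|e_\varphi|\,d\mu\,d\mu\le\epsilon\int[x]^qd\mu+C_\epsilon\Big(\int[x]^2d\mu\Big)^{q/2}. \tag{4.3}
$$
*The lemma also holds with $|\cdot|$ in place of $[\,\cdot\,]$ throughout.*

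*Proof.* Identity (4.1) follows from $\rho_\varphi(x,0)=K(x)\cdot\nabla\varphi(x)$. If $|y|\ge|x|/2$, each term of $e_\varphi$ is $O([x]^s)$, which gives (4.2). If $|y|\le|x|/2$, then $|K(x-y)-K(x)|\lesssim|y|/|x|^2$, so
$$
|e_\varphi|\lesssim \frac{|y|}{|x|}[x]^s+[y]^s\lesssim[y][x]^{s-1}.
$$
The Hölder and Young inequalities then give (4.3). ∎

Define
$$
\eta(s)=\frac{s^q}{1+s^q},\qquad f(s)=\int_0^s2s'\eta(s')\,ds',\qquad g(s)=s^2-f(s),
$$
and set $f_R(x)=R^2f(|x|/R)$, $g_R(x)=R^2g(|x|/R)$. Then $f(s)\approx s^2[s]^q$. Since $q>2$, we also have $g(s)\approx[s]^2$.

**Lemma 4.2 (Outer second moment).** *There is $\epsilon_1(d)>0$ such that, if $|m-1|\le\epsilon_1$ and $\frac d{dt}R^2=-\epsilon_1$, every measure $\mu$ of mass $m$ satisfies*
$$
\int\partial_tf_R\,d\mu+\mathcal Q_\mu[f_R]\le-\frac12\int\eta\Big(\frac{|x|}R\Big)d\mu+C\Big(\frac1{R^{2}}\int g_R\,d\mu\Big)^{q/2}. \tag{4.4}
$$
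*Moreover, $|\mathcal Q_\mu[f_R]|\lesssim\int\eta(|x|/R)\,d\mu$.*

*Proof.* By scaling, take $R=1$. We have $|D^2f|\lesssim\eta\approx[x]^q$, $K\cdot\nabla f=2\eta$, and
$$
L_0f=2s\eta'-2d\eta\le2(q-d)\eta=-\eta.
$$
Also,
$$
\partial_tf_R=\frac{\epsilon_1}2(sf'-2f)=\epsilon_1\int_0^ss'^2\eta'(s')\,ds'\lesssim\epsilon_1\eta .
$$
Both claims now follow from Lemma 4.1. ∎

**Lemma 4.3 (A compactly supported pair).** *Let $h=(1-|y|^{q+2})_+^4$ and $k=|y|^q(1-|y|)_+^2$. There is $R=R(d)$ such that $\psi=g_Rh\in C^3_c$ satisfies*
$$
L_0h\gtrsim k,\qquad L_0\psi+2d\,h\gtrsim k. \tag{4.5}
$$
*Moreover, $\psi\approx|y|^2h$, $\ |D^2h|+|D^2\psi-2I|\lesssim|y|^q$, and*
$$
\begin{gathered}
|h-\mathbf 1_{B_{1/2}}|+|\nabla h|+\big|\psi-|y|^2h\big|+|\nabla\psi-2yh|\lesssim k,\\
|\rho_h(x,y)|+|\rho_\psi(x,y)|\lesssim k(x)+k(y)\quad\text{for }|x|,|y|\ge\tfrac14.
\end{gathered} \tag{4.6}
$$

*Proof.* With $p=q+2$, we have in $B_1$
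$$
L_0h=2p|y|^q(1-|y|^p)^3+12p^2|y|^{2p-2}(1-|y|^p)^2\approx k.
$$
Let $s=|y|/R$. Since $L_0g_R\ge-2d+\eta(s)$ and $|\nabla h|\lesssim|y|k$,
$$
L_0\psi+2dh\ge\eta(s)h+R^2\big(cg(s)-Csg'(s)\big)k.
$$
As $sg'(s)\to0$, the bracket is bounded below by a positive constant for $s\ge s_0(d)$. For $s\le s_0$ and $R$ small, the right-hand side is at least $cs^q-CR^{q+2}s^q\gtrsim k$. This proves (4.5).

For the last bound in (4.6), write either gradient as $\zeta(|y|)y$. Then $|\zeta(s)|+|\zeta'(s)|\lesssim(1-s)_+^2$ for $s\ge\frac14$, and this majorant is monotone. The other bounds are immediate. ∎

### 4.2. Classification of eternal solutions

We use the classification of stationary states.

**Theorem 4.4** ([Li, Ma] for $d$ even, [Hy] for $d$ odd; see also [CY, Xu]). *Let $v>0$ be smooth and bounded, with $\int\langle x\rangle^2v<\infty$. If $\log v+2d\log|\cdot|*v$ is constant, then $v=U_{\lambda,y}$ for some $\lambda>0$ and $y\in\mathbb R^d$.*

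These references state the result for $\Phi=\frac1d\log(|\mathbb S^d|v)$, which solves $(-\Delta)^{d/2}\Phi=(d-1)!\,e^{d\Phi}$ with $e^{d\Phi}\in L^1$ and $\Phi=o(|x|^2)$.

**Proposition 4.5 (Liouville theorem).** *A nonzero limit solution on $\mathbb R$ is identically equal to $U_{\lambda,y}$, for some $\lambda\ge0$ and $y\in\mathbb R^d$.*

*Proof.* By Lemma 3.2 the mass is $1$. If some $\mu_t$ has an atom, then $\mu_t=\delta_y$, and Lemma 3.2(i) gives $\mu\equiv\delta_y$. We may therefore assume that $\mu_t=v(t)\,dx$ is a classical solution.

**Step 1.** *The second moment is finite.* For $t\le0$, set
$$
R(t)^2=R_0^2-\epsilon_1t,\qquad G(t)=\int g_{R(t)}v,\qquad J(t)=\int\eta\Big(\frac{|x|}{R(t)}\Big)v .
$$
Since $\mathcal Q_v[|x|^2]=0$, Lemma 4.2 gives
$$
G'\ge\tfrac12J-CR^{-q}G^{q/2},\qquad\text{where}\quad\int_{-\infty}^0R^{-q}\,dt=CR_0^{2-q}. \tag{4.7}
$$
Hence $G(t)^{1-q/2}\ge G(0)^{1-q/2}-CR_0^{2-q}$. Now $G(0)=o(R_0^2)$ as $R_0\to\infty$. For $R_0$ large, $G$ is therefore bounded on $(-\infty,0]$, and (4.7) shows that $J$ is integrable.

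For $t_1<0$, the last bound of Lemma 4.2 yields
$$
\Big|\int g_{R(t_1)}v(0)-G(t_1)\Big|\lesssim\int_{t_1}^0\!\int\eta\Big(\frac{|x|}{R(t_1)}\Big)v(t)\,dx\,dt.
$$
The inner integral is at most $J(t)$, and it tends to $0$ as $t_1\to-\infty$. By dominated convergence, $G(t_1)$ tends to $V=\int|x|^2v(0)$, which is thus finite.

**Step 2.** *Uniform integrability.* The second moment and the centre of mass are now conserved. We translate the latter to $0$. As $G\le V$, the argument above applies for every $R_0>0$ and gives $G(-\infty)=V$. Then (4.7) bounds $V-G(0)=\int f_{R_0}v(0)$. The origin of time being arbitrary,
$$
\int_{|x|\ge R_0}|x|^2v(t)\lesssim V^{q/2}R_0^{2-q}\qquad\text{for all }t\in\mathbb R,\ R_0>0.
$$

**Step 3.** *Vanishing of the dissipation.* By Step 2, every limit of time translates of $v$ has mass $1$, centre $0$ and second moment $V>0$. It has no atom, since an atom would carry all the mass. By tightness, there is $r>0$ such that $\int_{B_r(x)}v(t)\le\varepsilon_0$ for all $x$ and $t$. Lemma A.1 then bounds $v$ and its derivatives uniformly.

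It follows that $\mathcal F[v(t)]$ is bounded, and that (1.3) applies. Choose $t_n^\pm\to\pm\infty$ along which the dissipation tends to $0$ and $v(t_n^\pm)\to v^\pm$ in $C^1_{loc}$. Then $\nabla v^\pm+2dv^\pm K*v^\pm=0$, so $v^\pm>0$ and Theorem 4.4 applies. The two limits have the same centre and second moment, hence coincide.

The uniform bounds on $v$ and on its second moment give $\mathcal F[v(t_n^\pm)]\to\mathcal F[v^\pm]$. So $\mathcal F[v(t)]$ is constant, the dissipation vanishes identically, and Theorem 4.4 concludes. ∎

### 4.3. Quantization and motion of the centres

Assume that $T<\infty$ and that $\mu_T$ has an atom at $x_0$, of mass $N$. We introduce the self-similar variables
$$
w(\tau,z)=(T-t)^{d/2}u(t,x),\qquad z=\frac{x-x_0}{\sqrt{T-t}},\qquad\tau=-\log(T-t),
$$
in which
$$
\frac d{d\tau}\int\phi\,w=\mathcal Q_w[\phi]+\frac12\int(z\cdot\nabla\phi)\,w. \tag{4.8}
$$
We write $h_r=h(\cdot/r)$, $k_r=k(\cdot/r)$ and $\psi_r=r^2\psi(\cdot/r)$.

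**Proposition 4.6.** *The mass $N$ is an integer. For every small $r>0$ there is a $C^1$ curve $\xi(\tau)=(\xi_1,\dots,\xi_N)$, defined for large $\tau$, such that*
$$
w(\tau)-\sum_j\delta_{\xi_j(\tau)}\to0\ \text{ vaguely},\qquad\int\nabla\psi_r(z-\xi_j)\,w\,dz=0,\qquad\xi'(\tau)\to0. \tag{4.9}
$$
*It remains in a compact set of configurations independent of $r$, and its limit points are central.*

*Proof.* Let $\hat\mu_\tau$ be a limit of $w(\tau_n+\tau)$, with $\tau_n\to\infty$. It is the self-similar form of a limit solution on $(-\infty,0]$ equal to $N\delta_0$ at time $0$. By Lemma 3.2(i), it has mass $N$ and second moment $2dN(N-1)$ for all $\tau$.

**Step 1.** *Compact support.* Let $\phi=F(|z|-R)$, where $F$ vanishes on $(-\infty,0]$ and $F''(s)=\min(s_+,1)$. Put $\kappa(z)=F''(|z|-R)$. Then $0\le D^2\phi\le\kappa I$ and $\Delta\phi\ge\kappa$.

Since $\kappa$ is radially nondecreasing, $\rho_\phi(x,y)\le\kappa(x)+\kappa(y)$. If $|y|\le R/2$, we also have $\rho_\phi(x,y)\le2|\nabla\phi(x)|/R$. Hence, for $R=R(d,N)$ large,
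$$
\frac d{d\tau}\int\phi\,d\hat\mu\ge\big(1-2d\,\hat\mu(B_{R/2}^c)\big)\int\kappa\,d\hat\mu+\int\Big(\frac{|z|}2-\frac{4dN}R\Big)|\nabla\phi|\,d\hat\mu\ge\frac14\int\phi\,d\hat\mu.
$$
As $\int\phi\,d\hat\mu$ is bounded, it vanishes. So $\hat\mu_\tau$ is supported in $\overline B_R$.

**Step 2.** *Quantization.* By Lemma 3.2, the atoms of $\hat\mu_\tau$ have mass $1$. Off these finitely many points, the density locally solves a linear parabolic equation with bounded coefficients, and it vanishes for $|z|>R$. By the strong maximum principle, its zero set at time $\tau$ is open and closed in the complement of the atoms. The density is therefore zero.

Thus every limit point of $w(\tau)$ is a sum of $N$ unit masses at distinct points of $\overline B_R$. The set of limit points is compact, so these points are uniformly separated.

**Step 3.** *The centres.* Let $8r$ be smaller than this separation. When $w(\tau)$ is close to $\sum\delta_{z_j}$, the map $\xi\mapsto\int\nabla\psi_r(z-\xi)w\,dz$ is $C^1$-close to $\nabla\psi_r(z_j-\xi)$ near $z_j$. Since $D^2\psi_r(0)=2I$, it has a unique zero $\xi_j(\tau)$ there. The implicit function theorem makes these zeros $C^1$ curves.

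We differentiate this condition using (4.8). The Hessian of $\partial_l\psi_r$ vanishes at $0$, so the corresponding kernel $\rho$ is continuous at every point $(\xi_i,\xi_j)$. We obtain
$$
\xi'=-\nabla\mathcal E(\xi)+o(1),\qquad\mathcal E(Z)=2d\sum_{i<j}\log|z_i-z_j|-\frac14\sum_j|z_j|^2.
$$
Thus $\frac d{d\tau}\mathcal E(\xi)=-|\nabla\mathcal E(\xi)|^2+o(1)$. At late times, $\mathcal E(\xi)$ cannot cross a given regular value upwards. By Sard's theorem, $\mathcal E(\xi)$ converges. Then $\int_\tau^{\tau+1}|\nabla\mathcal E(\xi)|^2\to0$, and $\nabla\mathcal E(\xi)\to0$ because $\xi$ is Lipschitz. Finally, $\nabla_{z_j}\mathcal E=\nabla W_j(z_j)$. ∎

We define the *cores* and their masses by
$$
w_j(y)=w(\xi_j+y)\,\mathbf 1_{|y|<r/2},\qquad m_j=\int w_j\to1.
$$

### 4.4. Proof of Theorem 1.1

If $M>1$, then $T<\infty$ by Lemma 3.2(iii). Conversely, let $T<\infty$ and let $\mathcal S$ be the set of atoms of $\mu_T$. It is finite by Lemma 3.2(ii). It is nonempty, since otherwise tightness and Lemma A.1 would bound $u$ near $T$. If $M\le1$, then $\mu_T$ is a unit Dirac mass, and Lemma 3.2(i) forces $u_0$ to be one too. Hence $M>1$.

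Fix $x_0\in\mathcal S$. Let $\overline B_{\nu_j}(y_j)$ be a smallest closed ball of $w_j$-mass $\frac12$. Then $\nu_j\to0$ and $y_j\to0$.

Given $\tau_n\to\infty$, rescale $u$ so that this ball becomes $\overline B_1$ at time $0$. The blow-up time becomes $\nu_j^{-2}\to\infty$, so a subsequence converges to a limit solution $\mu$ on $\mathbb R$. We have $\mu_0(\overline B_1)\ge\frac12$, and no open unit ball has mass above $\frac12$. Proposition 4.5 gives $\mu\equiv U$. The convergence is locally uniform by Lemma 3.2(iv). Since $m_j\to1$,
$$
\|w_j-U_{\nu_j,y_j}\|_{L^1}\to0. \tag{4.10}
$$

Set $\lambda_j=\nu_j\sqrt{T-t}$ and $z_j=\xi_j+y_j$. By Lemma A.1, $u(t)$ converges locally uniformly off $\mathcal S$ to the density $u^*$ of $\mu_T$. Once all the cores are removed from $u(t)$, the rest converges to $u^*$ almost everywhere, and its mass tends to $M-\sum N(x_0)=\int u^*$. It therefore converges in $L^1$. This proves (1.6), and Proposition 4.6 gives the remaining assertions. ∎

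## 5. Linearized analysis in self-similar variables

We keep $x_0\in\mathcal S$ fixed. To a configuration $Z$ we associate
$$
W=2d\sum_i\log|z-z_i|-\frac{|z|^2}4,\qquad L_Z=\Delta-\nabla W\cdot\nabla=e^W\nabla\cdot(e^{-W}\nabla\,\cdot\,),
$$
and
$$
\mathfrak d(z)=\min_i|z-z_i|,\qquad\omega_s=[\mathfrak d]^s\langle z\rangle^{-1},\qquad\chi_j=\chi\big(2(z-z_j)/r\big).
$$
Unless stated otherwise, $Z=\xi(\tau)$, and $y=z-\xi_j$ near the $j$-th centre. The quantities to be controlled are
$$
P_s=\int\omega_sw,\qquad a_j=\int\chi_jw-1,\qquad V_j=\int\chi_j|y|^2w.
$$

### 5.1. The moment identity

Call a pair $(z,z')$ *close* if $|z-z'|<r/4$ and $\mathfrak d(z),\mathfrak d(z')\ge r/4$. Define the core term
$$
\mathcal R_j[\varphi]=\mathcal Q_{w_j}[\varphi]-\int L_0\varphi\,w_j .
$$

**Lemma 5.1.** *There is a bounded vector field $\mathfrak f(\tau,z)$, tending to $0$ locally uniformly and in $C^1(B_{r/4}(\xi_j))$ for each $j$, with the following property. Suppose that $\phi$, $\partial_\tau\phi$, $\langle z\rangle\nabla\phi$ and $D^2\phi$ are continuous and bounded, and that $|\rho_\phi(z,z')|\le\kappa(z)+\kappa(z')$ on close pairs, with $\kappa\geq0$. Then*
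$$
\frac d{d\tau}\int\phi w=\int\big(\partial_\tau\phi+L_\xi\phi+\mathfrak f\cdot\nabla\phi\big)w+\sum_j\mathcal R_j[\phi(\xi_j+\cdot)]+o\Big(\int_{\mathfrak d\ge r/4}\langle z\rangle\kappa\,w\Big), \tag{5.1}
$$
*uniformly in $\phi$.*

*Proof.* Let $\mathcal B_j=B_{r/2}(\xi_j)$. We split the double integral in (4.8) into three parts.

The pairs in $\mathcal B_j\times\mathcal B_j$ give the double integral in $\mathcal Q_{w_j}$.

The other pairs with $|z-z'|<r/4$ are close. They give the last term of (5.1), because
$$
\sup_z\,\langle z\rangle^{-1}\int_{B_{r/4}(z)\cap\{\mathfrak d\ge r/4\}}w\to0 .
$$

On the remaining pairs we undo the symmetrization. This gives $-2d\int(F\cdot\nabla\phi)w$, where $F(z)$ is the integral of $K(z-z')w(z')$ over the corresponding $z'$. We set
$$
\mathfrak f=2d\Big(\sum_{i:\,z\notin\mathcal B_i}K(z-\xi_i)-F\Big).
$$
By (4.9) and the decay of $K$, this field is bounded and tends to $0$ locally uniformly. On $B_{r/4}(\xi_j)$ we have $F=K*(w\mathbf 1_{\mathcal B_j^c})$, so the convergence holds there in $C^1$. ∎

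Lemma 4.1 describes $\mathcal R_j$ on functions that are flat at $0$. We also have
$$
\mathcal R_j[1]=0,\qquad\mathcal R_j[|y|^2]=2d-2d(m_j-1)^2. \tag{5.2}
$$
If $\phi=\varphi(\tau,y)$ is supported in $\{|y|\le r\}$, the first integrand in (5.1) is $\partial_\tau\varphi+L_0\varphi+E_j\cdot\nabla\varphi$, where
$$
E_j(y)=-\nabla W_j(\xi_j+y)-\xi_j'+\mathfrak f=E_j(0)+A_jy+O(|y|^2)+o(|y|),\qquad E_j(0)=o(1). \tag{5.3}
$$
Here $A_j=-D^2W_j(\xi_j)$ has trace $\frac d2\sigma_j$, and the constant in $O(|y|^2)$ does not depend on $r$.

### 5.2. Supersolutions and capacities

**Lemma 5.2.** *Let $(p,s)$ be $(q+2,q)$ or $(d+2,d+\frac12)$. For $Z$ in a compact set of configurations, there is a function $\Psi(z,Z)$ such that*
$$
\Psi\approx\omega_p,\qquad L_Z\Psi\le-c\,\omega_s,\qquad\langle z\rangle|\nabla\Psi|+|\partial_Z\Psi|\lesssim\omega_{p-1},\qquad|D^2\Psi|\lesssim\langle z\rangle^{-1}\omega_{p-2}.
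$$

*Proof.* Near $z_j$, let $\Theta=|y|^{q+2}$ in the first case and $\Theta=|y|^{d+2}-|y|^{d+5/2}$ in the second. There $L_Z-L_0$ is a bounded drift and $p-1>s$, so $L_Z\Theta\le-c\omega_s$ for small $|y|$. Near infinity, let $\Theta=|z|^{-1}$, so that $L_Z\Theta=-\frac12|z|^{-1}+O(|z|^{-3})$.

For small $\iota>0$, these formulas define $\Theta$ on the union of $N$ small balls and an exterior region where $\Theta<3\iota$. We put $\Theta=3\iota$ elsewhere. Let $F$ be smooth, concave and nondecreasing, equal to the identity on $[0,\iota]$ and constant on $[2\iota,\infty)$. Define
$$
\Psi=F(\Theta)-\epsilon\big(1-\chi(2\Theta/\iota)\big)e^{\Lambda\cdot z},\qquad\Lambda\in\mathbb R^d.
$$
On the compact set $\{\Theta\ge\iota\}$ we have $L_ZF(\Theta)\le0$, and $L_Ze^{\Lambda\cdot z}\ge c$ if $|\Lambda|$ is large. On $\{\Theta\le\iota\}$ the first term dominates if $\epsilon$ is then chosen small. ∎

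Let $H_i$ be the continuous function on $\mathbb R^d$ with
$$
L_ZH_i=0\ \text{ off }Z,\qquad H_i(z_j)=\delta_{ij},\qquad H_i(\infty)=0 .
$$
It is obtained by solving Dirichlet problems with data $\chi_i$ on an exhaustion of $\mathbb R^d\setminus Z$, using the barrier $|H_i-\chi_i|\le C\Psi$. By the maximum principle it is unique, hence continuous in $Z$, and it is positive off $Z$. The *capacity matrix* is
$$
C_{ji}(Z)=-\int_{\partial B_\varrho(z_j)}e^{-W}\partial_nH_i, \tag{5.4}
$$
which does not depend on the small radius $\varrho$. It is continuous in $Z$ and invariant under $O(d)$. Moreover,
$$
C_{ji}<0\ \text{ for }j\ne i,\qquad\sum_jC_{ji}>0. \tag{5.5}
$$
To see this, take a small regular value $\epsilon$ of $H_i$. By the divergence theorem, $-C_{ji}$ is the integral of $e^{-W}|\nabla H_i|$ over the part of $\{H_i=\epsilon\}$ near $z_j$. Likewise, $\sum_jC_{ji}$ is its integral over the part near infinity.

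### 5.3. Rough moment estimates

**Lemma 5.3.** *Let $Y=\int\Psi w\approx P_{q+2}$, with $\Psi$ the first function of Lemma 5.2. For every $\epsilon>0$ and all large $\tau$,*
$$
Y'\le-cP_q+C\sum_jV_j^{q/2},\qquad|a_j'|+|m_j-1-a_j|\lesssim P_{d+2}, \tag{5.6}
$$
$$
\Big|V_j'+2d\,a_j-2\int(y\cdot A_jy)\,w_j\Big|\le\epsilon(V_j+|a_j|)+C_\epsilon P_{d+2}. \tag{5.7}
$$

*Proof.* Apply (5.1) to $\Psi$ with $\kappa=C\langle z\rangle^{-2}$. Since $\xi'\to0$, we have $\partial_\tau\Psi+\mathfrak f\cdot\nabla\Psi=o(\omega_q)$. The core terms are bounded by (4.1) and (4.3). This proves the first estimate. For the second, apply (5.1) to $\chi_j$, which is constant on each core.

For (5.7), use $\chi_j|y|^2$. By (5.2),
$$
V_j'=2dm_j(1-m_j)+2\int(E_j\cdot y)w_j+O(P_{d+2}).
$$
The centring condition in (4.9) gives $|\int yw_j|\lesssim V_j+P_{d+2}$. We conclude with (5.3) and the bound $\int|y|^3w_j\le\epsilon V_j+C_\epsilon P_{d+2}$. ∎

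## 6. Refined convergence

In this section all the $\sigma_j$ are positive on $\mathcal Z(x_0)$. Thus $\sigma_j=\sigma_j(\xi(\tau))\ge\sigma_*>0$ for large $\tau$, with $\sigma_*$ independent of $r$. We introduce
$$
b_j=\int h_r(y)w-1,\qquad G_j=\int\psi_r(y)w>0,\qquad S_j=\int k_r(y)w,
$$
all of which tend to $0$.

### 6.1. Slow variation of the excess mass

**Lemma 6.1.** *Let $\tau_n\to\infty$ and $l_n\to0$, with $G_j(\tau_n)\lesssim l_n^2$. Along a subsequence, $\nu_j(\tau_n)/l_n\to\bar\nu\in[0,\infty)$, and $l_n^dw_j(\tau_n,l_n\cdot)\to U_{\bar\nu,0}$ narrowly.*

*Proof.* The rescaled measures have bounded second moments. By (4.10), a subsequence converges to some $U_{\bar\nu,\bar y}$, and the first moments converge. The centring condition and Hölder's inequality give
$$
\Big|\int yw_j\Big|\lesssim\int|y|^2w_j+\int_{|y|\ge r/2}h_r^{3/4}w\lesssim G_j^{3/4}=o(l_n).
$$
Hence $\bar y=0$. ∎

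**Proposition 6.2.** *Let $r$ be small, and set $\beta(\tau)=\max_j\sup_{s\ge\tau}b_j(s)$. For large $\tau$, the function $\beta$ is positive and*
$$
G_j+|b_j|\lesssim\beta,\qquad0\le-\beta'\lesssim\beta^{q/2}. \tag{6.1}
$$

*Proof.* In Steps 1 and 2, constants depend on $r$ only when this is indicated. The time $\tau$ is large depending on $r$.

**Step 1.** *The local mass and second moment.* We apply (5.1) to $h_r$ and $\psi_r$. By (4.6), the close pairs contribute $o(S_j)$. By Lemma 4.1,
$$
|\mathcal R_j[h_r]|+\big|\mathcal R_j[\psi_r-|y|^2]\big|\le\epsilon S_j+C_{\epsilon,r}G_j^{q/2}.
$$
Since $L_0h_r\gtrsim r^{-2}k_r$ and $|E_j\cdot\nabla h_r|\lesssim k_r$, we find for $r$ small that
$$
b_j'\ge-C_rG_j^{q/2}. \tag{6.2}
$$

For $\psi_r$, the term $E_j(0)$ drops out by the centring condition. Write $2y\cdot A_jy=\sigma_j|y|^2+2Q_j(y)$, where $Q_j$ is a harmonic quadratic form. By (4.6) and (5.3),
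$$
(E_j-E_j(0))\cdot\nabla\psi_r=\sigma_j\psi_r+2Q_jh_r+O(r\psi_r+r^2k_r).
$$
By (4.5), $\int L_0\psi_r\,w+2d\ge cS_j-2db_j$. Using (5.2) and $|m_j-1-b_j|\lesssim S_j$, we obtain
$$
G_j'\ge\frac c2S_j+(\sigma_j-Cr)G_j+2\int Q_jh_rw-2db_j-d|b_j|. \tag{6.3}
$$

**Step 2.** *Removal of the anisotropic term.* Since $L_0(|y|^2Q_j)=-2(3d-4)Q_j$, the function
$$
\gamma=\frac{|y|^2Q_j(y)}{3d-4}\,\chi(4y/r)
$$
satisfies
$$
L_0\gamma=-2Q_jh_r+O(r^2k_r),\qquad|\gamma|+|\partial_\tau\gamma|+|E_j\cdot\nabla\gamma|\lesssim r^2\psi_r .
$$
Its close pairs contribute $o(S_j)$.

We claim that $\mathcal R_j[\gamma]=o(G_j)$. The term containing $m_j-1$ in (4.1) is $o(G_j)$. For the other term, rescale by $\sqrt{G_j}$ and use Lemma 6.1. The kernel is $O(|x||y|)$ by (4.2), hence uniformly integrable, and it is continuous off the diagonal and at the origin. So every limit point of $G_j^{-1}\iint e_\gamma w_jw_j$ is a multiple of
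$$
\iint e_{|y|^2Q}\;dU_{\bar\nu,0}\,dU_{\bar\nu,0}
$$
for some harmonic quadratic form $Q$. This expression is linear in $Q$ and rotation invariant, so it vanishes. The claim follows.

Set $X_j=G_j+\int\gamma w=(1+O(r^2))G_j$. Adding (5.1) for $\gamma$ to (6.3) and fixing $r$ small, we get
$$
X_j'\ge\frac{\sigma_*}2X_j-3d(b_j)_++d(b_j)_-. \tag{6.4}
$$

**Step 3.** *Integration.* As $X_j$ is bounded, (6.4) implies
$$
0<X_j(\tau)\le3d\int_\tau^\infty e^{-\sigma_*(s-\tau)/2}(b_j)_+(s)\,ds .
$$
Thus $\beta>0$ and $G_j\lesssim\beta$. By (6.2), $b_j'\ge-C\beta^{q/2}$. It follows that $\beta(\tau)\le\beta(\tau')+C(\tau'-\tau)\beta(\tau)^{q/2}$ for $\tau<\tau'$, which is the second estimate in (6.1).

Finally, (6.4) gives $\int_{\tau-1}^\tau(b_j)_-\lesssim\beta(\tau)$. Together with the lower bound on $b_j'$, this yields $b_j\ge-C\beta$. ∎

Since $\beta'/\beta\to0$, we can use the following form of Gronwall's lemma. If $y\geq0$ satisfies $y'\le-cy+\Sigma$, where $\Sigma\geq0$ and $\int_\tau^{\tau+1}\Sigma\lesssim\beta(\tau)^p$, then $y\lesssim\beta^p$.

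### 6.2. Decay away from the cores

**Lemma 6.3.** *One has $V_j+|a_j|\lesssim\beta$, $a_j-b_j=o(\beta)$, $|a_j'|\lesssim\beta^{d/2}$, and*
$$
P_{q+2}+\int_\tau^{\tau+1}P_q\lesssim\beta^{q/2},\qquad P_{d+2}+\int_\tau^{\tau+1}P_{d+1/2}\lesssim\beta^{d/2}. \tag{6.5}
$$

*Proof.* We have $V_j\lesssim\beta+P_{q+2}$, and $P_{q+2}\le P_q\to0$. So (5.6) gives $Y'\le-cP_q+C\beta^{q/2}$, and the first bound in (6.5) follows. Since $|a_j-b_j|\lesssim P_{q+2}$, we get $V_j+|a_j|+|m_j-1|\lesssim\beta$.

Now let $\tilde Y=\int\Psi w\approx P_{d+2}$, with $\Psi$ the second function of Lemma 5.2. By (5.1), and Lemma 4.1 with $s=d$,
$$
\tilde Y'\le-cP_{d+1/2}+C\beta P_q+C\beta^{1/2}P_q^{(d-1)/q}.
$$
The last two terms have integral $O(\beta^{d/2})$ over unit intervals. This proves the second bound in (6.5). The bound on $a_j'$ follows from (5.6). ∎

### 6.3. The second moment law

**Proposition 6.4.** *As $\tau\to\infty$,*
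$$
V_j=\frac d{d-2}\nu_j^2+o(\beta),\qquad a_j=\frac{\sigma_j}{2(d-2)}\nu_j^2+o(\beta). \tag{6.6}
$$

*Proof.* **Step 1.** *The core carries the second moment.* Fix $R_0>0$ and a large time $\tau_0$. On $[\tau_0-1,\tau_0]$, let
$$
R(\tau)^2=R_0^2\beta(\tau_0)+\epsilon_1(\tau_0-\tau),
$$
and apply (5.1) to $\chi_jf_{R(\tau)}(y)$.

The functions $f_R$, $\nabla f_R$, $D^2f_R$ and $\partial_\tau f_R$ are bounded on $B_r$, uniformly in $R$. Hence the region $|y|\ge r/2$ and the close pairs contribute $O(P_{q+2})=o(\beta)$. In the core, $|E_j\cdot\nabla f_R|\le Cr^2\eta(|y|/R)$ with $C$ independent of $r$. We may assume that $r$ was fixed with $Cr^2\le\frac12$. Lemma 4.2 then gives
$$
\frac d{d\tau}\int\chi_jf_Rw\le C(\beta/R^2)^{q/2}+o(\beta).
$$
At time $\tau_0-1$ we have $R^2\ge\epsilon_1$, so the integral is $O(P_{q+2})$. Integrating in time, we find at time $\tau_0$
$$
\int_{|y|\ge R_0\sqrt\beta}|y|^2w_j\le\big(CR_0^{2-q}+o(1)\big)\beta .
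$$
Second moments therefore pass to the limit in Lemma 6.1 with $l=\sqrt\beta$. We obtain
$$
\int y\otimes y\,w_j=\frac{\nu_j^2}{d-2}\,I+o(\beta),
$$
and the first identity follows by taking the trace.

**Step 2.** *Balance with the excess mass.* Now (5.7) reads $V_j'=\sigma_jV_j-2da_j+o(\beta)$. Since $a_j'=o(\beta)$ and $\sigma_j'=o(1)$, the bounded function $D=V_j-2da_j/\sigma_j$ satisfies $D'=\sigma_jD+o(\beta)$. We integrate from $+\infty$, using $\sigma_j\ge\sigma_*$ and the monotonicity of $\beta$. This gives $D=o(\beta)$, which is the second identity. ∎

### 6.4. The flux law

Choose $\Lambda(\tau)\to\infty$ so slowly that $\xi$, $\log\beta$ and $a_j/\beta$ oscillate by $o(1)$ on $[\tau,\tau+\Lambda(\tau)]$. By (6.6), so does $\nu_j^2/\beta$.

**Proposition 6.5.** *As $\tau\to\infty$,*
$$
\frac{a_j(\tau+\Lambda)-a_j(\tau)}\Lambda=-c_d\sum_iC_{ji}(\xi)\,e^{W_i(\xi_i)}\nu_i^d+o(\beta^{d/2}). \tag{6.7}
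$$

*Proof.* Let $\tau_n\to\infty$, and write $\beta_n=\beta(\tau_n)$, $\Lambda_n=\Lambda(\tau_n)$. We may assume that $\xi(\tau_n)\to Z$ and $\nu_j(\tau_n)/\sqrt{\beta_n}\to\bar\nu_j$.

**Step 1.** *The averaged outer density.* Consider
$$
\bar w_n=\frac1{\Lambda_n\beta_n^{d/2}}\int_{\tau_n}^{\tau_n+\Lambda_n}w\,d\tau .
$$
By (6.5), a subsequence converges vaguely on $\mathbb R^d\setminus Z$ to a measure $\bar w$ with $\int\omega_{d+1/2}\,d\bar w<\infty$.

We average (5.1) in the same way for three types of test functions: $\phi\in C_c^\infty(\mathbb R^d\setminus Z)$, the cut-offs $\chi_j$, and $\phi_j=\chi_j|y|^{d+2}$. In each case:

- The terms with $\partial_\tau\phi$ and $\mathfrak f$, and the close pairs, are $o(P_{d+1})$. They disappear in the limit.
- The function $L_\xi\phi$ has compact support and is $O(\mathfrak d^{d+1})$. By the bound on $P_{d+1/2}$, its contribution converges to $\int L_Z\phi\,d\bar w$.

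For the first type, $\int\phi w=O(P_{d+2})$, so the averaged left-hand side of (5.1) is $O(1/\Lambda_n)$. Lemma 4.1 with $s=d+3$ bounds the core terms by $C\beta^{1/2}P_{d+2}$. Therefore $\int L_Z\phi\,d\bar w=0$. By elliptic regularity,
$$
\bar w=e^{-W}v\,dz,\qquad v\ge0,\qquad L_Zv=0\ \text{ on }\mathbb R^d\setminus Z .
$$

**Step 2.** *The core term of order $d+2$.* Let $e=e_{|y|^{d+2}}$. By (4.2), the pairs with $\max(|x|,|y|)\ge R\sqrt{\beta_n}$ contribute at most $CR^{-1/2}\beta_n^{1/4}P_q$ to $\iint e\,w_jw_j$. By (6.5), this is $O(R^{-1/2}\beta_n^{d/2})$ on average. On the other pairs we use Lemma 6.1. The term of (4.1) containing $m_j-1$ is $O(\beta P_q)$, which is negligible. So the normalized average of $\mathcal R_j[\phi_j]$ converges to $\mathfrak c\,\bar\nu_j^d$, where $\mathfrak c=-d\iint e\,UU$.

To compute $\mathfrak c$, apply $\mathcal Q_U[\varphi]=0$ and (4.1) to $\varphi=|y|^{d+2}\chi(y/R)$, and let $R\to\infty$. The double integrals converge by (4.2), since $\int|y|^{d-1}U<\infty$. In the radial variable $\varrho$, the function $L_0\varphi=\varrho^{d+1}(\varrho^{-d-1}\varphi')'$ is supported in $[R,2R]$, where $U\sim c_d\varrho^{-2d}$. This gives $\mathfrak c=(d+2)c_d|\mathbb S^{d-1}|$.

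Since $\int\phi_jw=O(P_{d+2})$, we conclude that
$$
\int L_Z\phi_j\;e^{-W}v=-(d+2)c_d|\mathbb S^{d-1}|\,\bar\nu_j^d. \tag{6.8}
$$

**Step 3.** *Identification of $v$.* For large $|z|$, Harnack's inequality on $B_{1/|z|}(z)$ and the bound on $\bar w$ give $v(z)\lesssim|z|^{d+1}e^{W(z)}\to0$.

Near $z_j$ we use the classical argument of [GS]. The drift is $O(|y|^{-1})$, so Harnack's inequality holds on small spheres with a uniform constant. By the maximum principle, $v\ge H_j\min_{\partial B_\varrho(z_j)}v$ outside $B_\varrho(z_j)$. Hence $v$ is bounded near $z_j$. Let $\theta_j=\liminf_{z\to z_j}v$. Harnack's inequality for $v-\theta_j+\epsilon$ gives $v\le\theta_j+C\epsilon$ on a sequence of shrinking spheres, and therefore between them. So $v\to\theta_j$, and $|y||\nabla v|\to0$ by interior estimates.

By uniqueness, $v=\sum_i\theta_iH_i$. Green's formula shows that the left-hand side of (6.8) equals $-(d+2)|\mathbb S^{d-1}|e^{-W_j(z_j)}\theta_j$. Hence
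$$
\theta_j=c_de^{W_j(z_j)}\bar\nu_j^d .
$$

**Step 4.** *Conclusion.* For $\phi=\chi_j$ the core terms vanish, and
$$
\frac{a_j(\tau_n+\Lambda_n)-a_j(\tau_n)}{\Lambda_n\beta_n^{d/2}}\to-\int e^{-W}\nabla\chi_j\cdot\nabla v=-\sum_iC_{ji}\theta_i .
$$
The sequence $\tau_n$ was arbitrary, so (6.7) follows. ∎

### 6.5. Precise asymptotic behaviour and proof of Theorem 1.2

**Step 1.** *The reduced system.* Let $\tau_{n+1}=\tau_n+\Lambda(\tau_n)$, and let $\tilde a_j$ be the piecewise affine interpolation of $a_j$ at these times. Then $\tilde a_j=a_j+o(\beta)$. By (6.6) and (6.7), $\tilde a_j\ge-o(\beta)$ and, almost everywhere,
$$
\tilde a_j'=-\sum_iD_{ji}(\xi)(\tilde a_i)_+^{d/2}+o(\beta^{d/2}),\qquad D_{ji}=c_dC_{ji}e^{W_i(z_i)}\Big(\frac{2(d-2)}{\sigma_i}\Big)^{d/2}.
$$
By compactness, $D$ satisfies the inequalities (5.5) uniformly in $\tau$.

**Step 2.** *The total excess.* Let $\mathcal A=\sum_j\tilde a_j$. Since $b_j=\tilde a_j+o(\beta)$, we have $\beta(\tau)\approx\sup_{s\ge\tau}\mathcal A(s)$. The column sums of $D$ are positive. Thus $-\mathcal A'\approx\mathcal A^{d/2}$ whenever $\mathcal A(\tau)\ge\frac12\sup_{s\ge\tau}\mathcal A(s)$.

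The supremum of $\mathcal A$ over $[\tau,\infty)$ is positive and attained, and $\mathcal A$ is strictly decreasing near any point where it is attained. It is therefore attained at $\tau$. Hence $-\mathcal A'\approx\mathcal A^{d/2}$ for all large $\tau$, and
$$
\beta\approx\mathcal A\approx\tau^{-\alpha},\qquad\alpha=\frac2{d-2}.
$$

**Step 3.** *Each scale.* The bounded functions $x_j=\tau^\alpha\tilde a_j$ satisfy $x_j\ge-o(1)$, $\sum_jx_j\ge c$, and
$$
\tau x_j'=F_j(x,\xi)+o(1),\qquad F_j(x,\xi)=\alpha x_j-\sum_iD_{ji}(\xi)(x_i)_+^{d/2}.
$$
If $x_j$ is small, then some other $x_i$ is not. Since $D_{ji}\le-c$, we then have $\tau x_j'\ge c'>0$. Hence $\liminf x_j>0$. By (6.6), $\nu_j\approx\tau^{-1/(d-2)}$, which proves (ii).

**Step 4.** *The constants.* Under the assumption of (iii), $D(\xi)\to D(Z)$. Let $\bar x$ and $\underline x$ be the componentwise upper and lower limits of $x$. Each $F_j$ is nondecreasing in $x_i$ for $i\ne j$. If $F_j(\bar x,Z)<0$, then at late times $\tau x_j'\le-c$ whenever $x_j$ is near $\bar x_j$, which is impossible. Arguing in the same way for $\underline x$, we get
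$$
F_j(\bar x,Z)\ge0\ge F_j(\underline x,Z)\qquad\text{for all }j .
$$
Let $\vartheta=\max_i\bar x_i/\underline x_i$ be attained at $i=j$. Then
$$
\alpha\vartheta\,\underline x_j=\alpha\bar x_j\ge\sum_iD_{ji}\bar x_i^{d/2}\ge\vartheta^{d/2}\sum_iD_{ji}\underline x_i^{d/2}\ge\alpha\vartheta^{d/2}\underline x_j .
$$
So $\vartheta\le1$, and $x$ converges to a positive zero of $F(\cdot,Z)$. The same comparison shows that this zero is unique. Writing it as $\sigma_j\ell_j^2/(2(d-2))$ gives (1.8), and (iii) follows from (6.6).

For $N=1$ we have $Z=0$, $\sigma_1=1$ and $W_1(0)=0$. The function $H_1$ is proportional to $\int_{|z|}^\infty\varrho^{d+1}e^{-\varrho^2/4}d\varrho$, so
$$
C_{11}=\frac{|\mathbb S^{d-1}|}{2^{d+1}\Gamma(d/2+1)} .
$$
Since $c_d|\mathbb S^{d-1}|=2\Gamma(d)/\Gamma(d/2)^2$, equation (1.8) becomes (1.7). ∎

## 7. Existence of collisions

We now prove Theorem 1.4.

**Step 1.** *Continuity of the blow-up time.* Let $u_0^n\to u_0$ in $L^1\cap L^\infty$. Local well-posedness gives $\liminf T_n\ge T$. Suppose that $T_n\ge T+\delta$ along a subsequence. Then $u$ extends to a limit solution beyond $T$. By Lemma 3.2(ii), a point $x_0\in\mathcal S$ has $N(x_0)=1$, so Section 6 applies to it.

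Take $t_n\uparrow T$, and let $\alpha_n\approx\beta>0$ be the value of $a_1$ for $u$ at time $t_n$. After extraction, $\|u^n(t_n)-u(t_n)\|_{L^1}\le\alpha_n^2$. Let $w^n(s)$, $0\le s\le1$, be the self-similar form of $u^n$ relative to $x_0$ and to the time $2T-t_n$, with $s=0$ corresponding to $t_n$.

Up to an $L^1$ error $\alpha_n^2$, the function $w^n(0)$ is the profile $w$ of $u$ at time $t_n$, contracted by a factor $\sqrt2$. Thus $w^n(0)\to\delta_0$ vaguely. By Lemma 3.2(i), $w^n(s)\to\delta_0$ uniformly on $[0,1]$. This closeness and the mass bound are all that the construction of the centre and Lemmas 5.1 and 5.3 require. They therefore apply to $w^n$ as $n\to\infty$.

At the contracted centre of $w$, the centring condition for $w^n(0)$ holds up to $O(\alpha_n)$. So the two centres differ by $O(\alpha_n)$. By (6.5) and (6.6), the quantities attached to $w^n$ satisfy at $s=0$
$$
P_{q+2}=o(\alpha_n),\qquad a_1=(1+o(1))\alpha_n,\qquad V_1=(d+o(1))\alpha_n .
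$$
As long as $V_1\le3d\alpha_n$, the first two estimates persist by (5.6). Since $A_1=\frac12I$, estimate (5.7) gives $V_1'=V_1-2d\alpha_n+o(\alpha_n)$. Hence
$$
V_1(s)=d\alpha_n\big(2-e^s+o(1)\big)\qquad\text{on }[0,1].
$$
This is negative at $s=1$, a contradiction. So $T_n\to T$.

By (3.2) and conservation of mass, $\mu_T$ then depends continuously on $u_0$ for the narrow topology.

**Step 2.** *A connectedness argument.* Let $2<M<3$. For an even datum of mass $M$, Theorem 1.1 leaves three possibilities for the atomic part of $\mu_T$:
$$
\text{(a) }\ \delta_0,\qquad\text{(b) }\ \delta_x+\delta_{-x}\ \text{ with }x\ne0,\qquad\text{(c) }\ 2\delta_0 .
$$
The datum $MU$ is of type (a). Indeed, both $\mathcal S$ and the limit configurations of Proposition 4.6 are then finite and rotation invariant.

Next consider $\frac M2(U_{\lambda,e}+U_{\lambda,-e})$ with $|e|=1$. Its blow-up time tends to $0$ with $\lambda$. Otherwise a limit solution would start with atoms of mass $M/2>1$, against Lemma 3.2(ii). By (3.2), $0\notin\mathcal S$ for small $\lambda$, so this datum is of type (b).

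Suppose that no datum on the segment joining these two is of type (c). A limit of data of type (a) satisfies $\mu_T\ge\delta_0$, so it is of type (a). A limit of data of type (b) satisfies $\mu_T\ge\delta_x+\delta_{-x}$ for some $x\in\mathbb R^d$, so it is of type (b). The segment is then the union of two disjoint nonempty closed sets, which is impossible. ∎

## Appendix A. $\varepsilon$-regularity

Planar versions of the next lemma appear in [SS] and [BC1].

**Lemma A.1.** *For every $M$ there is $\varepsilon_0>0$ with the following property. Let $u$ be a smooth solution of mass at most $M$, with $\int_{B_r(x_0)}u(t)\le\varepsilon_0$ for all $t\in[t_0-r^2,t_0]$. Then, for every $n\ge0$,*
$$
|\nabla^nu|\le C(n,M)\,r^{-d-n}\qquad\text{on }[t_0-r^2/4,t_0]\times B_{r/2}(x_0).
$$

*Proof.* We may take $r=1$, $x_0=0$ and $t_0=1$. Let $D(t,x)=\min(\sqrt t,1-|x|)$, and let $A^d$ be the maximum of $D^du$ on $[0,1]\times\overline B_1$. Rescale $u$ around a maximum point into a solution $v$ with $v(0,0)=1$. Then $v\le2^d$ on $[-A^2/4,0]\times B_{A/2}$.

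Suppose that $A\ge4$. Then $K*v$ and its divergence $(d-2)|x|^{-2}*v$ are bounded by $C(M)$ on $[-1,0]\times B_1$. The local maximum estimate for linear parabolic equations with bounded coefficients [Lie, Theorem 7.36] gives
$$
1=v(0,0)\le C(M)\int_{-1}^0\!\int_{B_1}v\le C(M)\varepsilon_0 .
$$
This is false for $\varepsilon_0$ small. Hence $A<4$, which bounds $u$ on interior cylinders. Locally, $K*u$ has at least one more bounded derivative than $u$. Interior parabolic estimates then give the remaining bounds by induction. ∎
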